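\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\hk}{{\mathsf t}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Tr}{\mathrm{Tr}}
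\newcommand{\val}{\mathrm{val}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{A Waldspurger Formula for $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{\bf Introduction}

In \cite{GS}, Gan and Savin attach $\gamma$-factors to $G_2\times \GL_r$ by lifting to $\GL_7$. They point out that a definition of this kind does not connect L-values with periods. The purpose of this paper is to establish such a connection, between the Fourier coefficients of certain automorphic forms on $G_2$ and the values of their $G_2\times\GL_2$ L-functions.
\vskip 5pt

Let $k$ be a number field and $\tau$ a cuspidal representation of $\PGL_2$ over $k$. Arthur's conjecture predicts square-integrable automorphic representations $\pi$ of $G_2$ whose lift to $\GL_7$ is
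\[ \tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}\boxplus \Sym^2\tau. \]
These form the {\em long root} A-packets. Their Fourier coefficients are indexed by \'etale cubic $k$-algebras $E$. Write $\Ind_E^k 1=1\oplus\rho_E$. Then $L(1,\pi\times\rho_E)$ contains the central value $L(1/2,\tau\times\rho_E)$ as a factor. For holomorphic forms of level one over $\mathbb Q$, Gross conjectured that this central value is essentially the square of the $E$-th Fourier coefficient; see \cite[Conjecture 1.1]{BHLS2}.
\vskip 5pt

Our main result, Theorem \ref{T:main}, proves a formula of this kind over an arbitrary number field and for every non-dihedral $\tau$, with no condition on the ramification or the archimedean type of $\tau$. We construct a space $V(\tau)$ of square-integrable automorphic forms on $G_2$ in the above near equivalence class, with the following properties.
\vskip 5pt

\begin{itemize}
\item {\em Period identity}: the $E$-th Fourier coefficient on $V(\tau)$ is a period of $\tau$ over the torus of the discriminant field of $E$, against the cubic character defined by $E$.
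\vskip 5pt
\item {\em Nonvanishing}: this coefficient is nonzero if and only if $L(1/2,\tau\times\rho_E)\ne0$ and there is no local obstruction.
\vskip 5pt
\item {\em Waldspurger formula}: as $E$ varies with fixed behaviour at the bad places, the square of its absolute value is proportional to $L(1/2,\tau\times\rho_E)$.
\end{itemize}
\vskip 5pt

As an application, if $L(1/2,\tau)\neq0$, then $L(1/2,\tau\times\rho_E)\ne0$ for infinitely many non-Galois cubic fields $E$ (Corollary \ref{C:nonvan}).
\vskip 5pt

Let us recall the earlier work. Jiang and Rallis \cite{JR} treated Eisenstein series. For algebras $E=\mathbb Q\times K$, Pollack \cite{Po} proved Gross's conjecture in weight $12$, and Kim and Yamauchi \cite{KY} treated squarefree level under Arthur's conjecture. There the problem reduces to Waldspurger's theorem on forms of half-integral weight \cite{W1}. Cubic fields were reached by Baki\'c, Horawa, Li-Huerta and Sweeting \cite{BHLS1,BHLS2} for dihedral holomorphic $\tau$, by a theta lift from $\mathrm{PU}_3$ which has no counterpart for other $\tau$. The long root packets are also the one family of non-generic A-packets of $G_2$ which the known theta correspondences do not construct; see \cite{GG} and the introduction of \cite{GST}.
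\vskip 5pt

The reader may wonder where the cubic character comes from. It comes from the triple cover of $G_2$ over $k[\sqrt{-3}]$. This cover splits over $G_2(\A_k)$, and $V(\tau)$ is cut out from the restriction to $G_2(\A_k)$ of the minimal representation of Savin \cite{Sa} and Ginzburg--Rallis--Soudry \cite{GRS}. A Fourier coefficient of this restriction is a one-parameter sum of orbital integrals, and so is a toric period of a Poincar\'e series on $\PGL_2$. We match the two sums term by term.
\vskip 5pt

Several ingredients have precedents. Tensor products of minimal representations were studied by Dvorsky and Sahi \cite{DS}, and periods against two cubic theta functions on $\GL_2$ by Ginzburg, Jiang and Rallis \cite{GJR}. At places where $E$ is not a field, our comparison reduces to that of Iwaniec and Jacquet \cite{Ja}. At the other places it rests on the identity of Duke and Iwaniec \cite{DI}, which Mao and Rallis \cite{MR} used for the cubic Shimura correspondence. To separate the spectrum we use the weak lifting of Gan, Shin and Takanashi \cite{GST}.
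\vskip 5pt

We should also say what is not proved. As in \cite{W1}, the formula compares coefficients of the same local type at a finite set $S$ of places. We neither evaluate the local factors at $S$ nor identify the local components of $V(\tau)$ there, so we do not obtain Gross's conjecture in its normalized classical form. Algebras of square discriminant are excluded.
\vskip 10pt

\section{\bf The Lift from $\PGL_2$ to $G_2$}

Let $\A$ be the adele ring of $k$. Fix a nontrivial character $\psi$ of $k\backslash\A$, and use the associated self-dual measures. The letter $F$ usually denotes a completion $k_v$. If $v$ is finite, it has integers $\OO$, uniformizer $\varpi$ and residue field $\F_q$. We write $[J]=J(k)\backslash J(\A)$ for a $k$-group $J$.

\subsection{\bf The group}
Let $G$ be the split group of type $G_2$, with short simple root $\alpha$ and long simple root $\beta$. Choose root vectors $e_0,e_1$ for $\beta,\alpha$ and set
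\[ e_2=[e_0,e_1],\quad e_3=[e_2,e_1],\quad e_4=[e_3,e_1],\quad e_5=[e_3,e_2]=[e_0,e_4]. \]
We shall use the following subgroups.
\begin{itemize}
\item $P=MN$ is the Heisenberg parabolic, with $N=\exp\langle e_0,e_2,e_3,e_4,e_5\rangle$ and center $Z=\exp\langle e_5\rangle$. The Levi factor $M\cong\GL_2$ acts on $e_5$ by $\det$, and $\delta_P=|\det|^3$.
\item $C=\exp\langle e_3,e_4,e_5\rangle$ is a maximal abelian subgroup of $N$.
\item $\SL_2$ is the subgroup attached to $\beta$. We write its elements as matrices in the basis $(e_2,e_1)$, so that $n(\sigma)=\exp(\sigma e_0)=\mat1\sigma01$.
\end{itemize}
For an unramified character $\mu$ of $F^\times$, let $c(\mu)$ be the Satake parameter of the normalized induced representation $I_P(\mu)=\Ind_P^G(\mu\circ\det)$. Its eigenvalues in the $7$-dimensional representation are
\[ \mu(\varpi)^{\pm1}q^{\pm1/2},\quad \mu(\varpi)^{\pm2},\quad 1. \]
We write $c(\tau_v)=c(\mu)$ if $\tau_v$ is the unramified representation of $H=\PGL_2$ attached to $(\mu,\mu^{-1})$.

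\subsection{\bf Fourier coefficients and toric periods}
Let $\Lambda$ be the space of linear forms $\lambda=(\lambda_0,\lambda_2,\lambda_3,\lambda_4)$ on $\mathrm{Lie}(N/Z)$, where $\lambda_i=\lambda(e_i)$. Each $\lambda$ gives a character $\psi_\lambda$ of $N$ and a binary cubic form
\[ f_\lambda(t)=\lambda\bigl(\Ad(\exp(-te_1))e_0\bigr)=\lambda_0+\lambda_2t+\lambda_3t^2/2+\lambda_4t^3/6. \]
Put $\Delta=\Delta(\lambda)=\frac49\,\mathrm{disc}(f_\lambda)$ and $\lambda^m=\lambda\circ\Ad(m)$, so that $\Delta(\lambda^m)=\det(m)^2\Delta(\lambda)$. The $M$-orbits with $\Delta\ne0$ correspond to \'etale cubic algebras $E$ (see \cite{GGS}), and we write $\rho_\lambda=\rho_E$. For $\lambda\in\Lambda(k)$, set
\[ a_\lambda(\varphi)=\int_{[N]}\varphi(n)\,\psi_\lambda(n)^{-1}\,dn. \]
We call $\lambda$ {\em good} at a finite place $v\nmid 6$ if it is integral and $\val(\Delta)\le1$. This means that it defines the maximal order of an algebra $E_v$ which is not totally ramified.
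\vskip 5pt

Let $K=k[\sqrt\Delta]$, and embed $T=K^\times/k^\times$ in $H$ by $p+p'\sqrt\Delta\mapsto\mat p{\Delta p'}{p'}p$. The element $\sqrt\Delta$ orders the roots of $f_\lambda$ cyclically, so the Galois group of $K$ acts on them through $\mathbb Z/3$. After a choice of $\mathbb Z/3\cong\mu_3(\C)$, made in \eqref{E:kummer} below, class field theory gives a character $\chi=\chi_\lambda$ of $[T]$ with $\Ind_K^k\chi=\rho_\lambda$. The same construction works locally. Since $M$ is connected, the isomorphism
\begin{equation}\label{E:transport}
\sqrt{\Delta(\lambda^m)}\mapsto\det(m)\sqrt{\Delta(\lambda)}\quad\text{identifies $\chi_{\lambda^m}$ with $\chi_\lambda$.}
\end{equation}
When $K$ is a field, we put
\[ P_\lambda(u)=\int_{[T]}u(t)\chi(t)\,dt. \]
The measure depends on a finite set $S$ outside which $\lambda$ is good. For $v\notin S$, the group $T(F)\cap H(\OO)$ has volume $1$. For $v\in S$, we fix a Haar measure depending only on the algebra $K_v$.

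\subsection{\bf Recollection of \cite{Sa} and \cite{GRS}}
For a ring $R$, put $R'=R[\omega]/(\omega^2+\omega+1)$, with conjugation $x\mapsto\bar x$ and trace $\Tr$. Put $\delta=\omega-\omega^2$, so that $\delta^2=-3$, and $\psi'=\psi\circ\Tr$. On each field factor of $F'$, we embed $\mu_3$ in $\C^\times$ by $\omega\mapsto e^{2\pi i/3}$. Let $(\,,\,)$ be the product of the cubic Hilbert symbols of these factors. Conjugation inverts it, so it is trivial on $F^\times\times F^\times$.
\vskip 5pt

Let $\widetilde G(\A')$ be Matsumoto's triple cover of $G(\A')$. It splits canonically over the root subgroups. By the triviality just noted, these splittings generate a splitting over $G(\A)$, compatible with the one over $G(k')$.
\vskip 5pt

The theta representation $\Theta=\otimes_v\Theta_v$ is an irreducible genuine automorphic representation of $\widetilde G(\A')$, obtained as a residue of the Borel Eisenstein series. If $k'=k\times k$, it is a product of two such representations with opposite central characters. We always take smooth vectors. Call $\lambda'\in\Lambda(F')$ {\em minimal} if, on each field factor, $f_{\lambda'}$ is a multiple of the cube of a linear form. We need three facts from \cite{Sa,GRS}.
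\vskip 5pt
\begin{itemize}
\item[($\Theta1$)] $\Theta$ has a single cuspidal exponent. It is along the Borel subgroup, with real part $-(\omega_\alpha+\omega_\beta/3)$, where $\omega_\alpha,\omega_\beta$ are the fundamental weights.
\item[($\Theta2$)] For finite $v$, the twisted Jacquet module $(\Theta_v)_{N(F'),\psi'_{\lambda'}}$ vanishes unless $\lambda'$ is minimal.
\item[($\Theta3$)] For almost all $v$, this module is one-dimensional when $\lambda'=e_4^*=(0,0,0,1)$.
\end{itemize}
\vskip 5pt

Let $W_\theta(g)$ be the Fourier coefficient of $\theta\in\Theta$ along $N(\A')$ for the character $\psi'_{e_4^*}$. There is a finite set $S_0$ of places such that
\[ W_\theta(g)=W_S(g_S)\prod_{v\notin S}W_v^0(g_v),\qquad W_v^0(1)=1, \]
whenever $S\supset S_0$ and $\theta$ lies in the space $\Theta_S$ of vectors fixed by $G(\OO_v')$ for all $v\notin S$. We include in $S_0$ the archimedean places, those dividing $6$, those where $\psi$ ramifies, and those with $q\le16$.
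\vskip 5pt

The root group of $-\alpha$ acts trivially on the line in ($\Theta3$), since its character is normalized by a torus. By strong approximation, $W_\theta$ is left invariant under this root group at all places. So $W_\theta$ is a degenerate Whittaker coefficient, and the corresponding local spaces of functionals are finite-dimensional. Thus, for a pure tensor $\theta$, the function $W_S$ is a finite sum of products of local functions $W_v$. We may take each $W_v$ in the span of the restrictions to $\widetilde G(F')$ of the global coefficients.

\subsection{\bf Definition of the lift}
By ($\Theta1$) and \cite[I.4.1]{MW}, on a Siegel set of $G(\A)$ the function $|\theta|^2\delta_B^{-1}$ is bounded by a multiple of the character
\[ \tfrac83\omega_\beta-2(\omega_\alpha+\omega_\beta)=-2\alpha-\tfrac23\beta. \]
Hence the restriction of $\theta$ to $[G]$ is square-integrable, together with all its derivatives.

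\begin{definition}
Let $\pr_\tau$ be the orthogonal projection of $L^2([G])$ onto the sum of the irreducible subrepresentations with Satake parameter $c(\tau_v)$ for almost all $v$. Let $V_S(\tau)$ be the closure of $\pr_\tau(\Theta_S)$. We define $V(\tau)$ to be the space of automorphic forms in $\bigcup_SV_S(\tau)$.
\end{definition}

Thus $V(\tau)$ is a direct sum of irreducible square-integrable automorphic representations, all in the near equivalence class of the long root parameter of $\tau$.

\subsection{\bf The main theorem}

\begin{thm}\label{T:main}
Let $k$ be a number field and $\tau$ a non-dihedral cuspidal representation of $\PGL_2(\A)$.
\vskip 5pt
\noindent (i) Let $\lambda\in\Lambda(k)$ have non-square discriminant. Then $a_\lambda$ is nonzero on $V(\tau)$ if and only if
\[ L(1/2,\tau\times\rho_\lambda)\ne0\quad\text{and}\quad\Hom_{T(k_v)}(\tau_v\otimes\chi_v,\C)\ne0\ \text{ for all $v$.} \]
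\vskip 5pt
\noindent (ii) Let $\varphi\in V(\tau)$, and let $S$ be a finite set of places, sufficiently large in terms of $\varphi$. Suppose that $\lambda,\lambda'\in\Lambda(k)$ have non-square discriminants and are good outside $S$, and that $\lambda'=\lambda^m$ in $\Lambda(k_S)$ with $m\in M(k_S)$. Then
\[ \delta_P(m)\,|a_{\lambda'}(\varphi)|^2\cdot L(1/2,\tau\times\rho_\lambda)=|a_\lambda(m\varphi)|^2\cdot L(1/2,\tau\times\rho_{\lambda'}). \]
\end{thm}

\begin{cor}\label{C:nonvan}
Let $\tau$ be as above. If $L(1/2,\tau)\ne0$, then $V(\tau)\ne0$. If $V(\tau)\ne0$, there is a finite set $S$ with the following property. Given \'etale cubic algebras $E_v$ at finitely many places $v\notin S$, there are infinitely many non-Galois cubic fields $E$ with these completions such that $L(1/2,\tau\times\rho_E)\ne0$.
\end{cor}
\vskip 5pt

\noindent{\bf Remarks:}
\vskip 5pt
\noindent (i) The local condition in Theorem \ref{T:main}(i) is automatic if $K_v$ is split or $\tau_v$ is a principal series representation \cite{W2}.
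\vskip 5pt
\noindent (ii) The theorem comes from a {\em linear} identity between Fourier coefficients and toric periods, Theorem \ref{T:identity} below. One may view it as a cubic analogue of Shintani's formula for the coefficients of forms of half-integral weight.
\vskip 10pt

\section{\bf Orbital Integrals}

\subsection{\bf Coordinates}
Let $W=W_v$ be one of the local functions above. Write $\bar n(\sigma)=\mat10\sigma1$, and define in the cover
\[ w(y)=n(-1/y)\,\bar n(y)\,n(-1/y),\qquad h(u)=w(1)^{-1}w(u). \]
These lift $\mat0{-1/y}y0$ and $\diag(u,u^{-1})$. For $z\in F'$ and $g\in\widetilde{\SL}_2(F')$, put $\WW(z,g)=W(\exp(-ze_1)g)$. Then
\begin{equation}\label{E:left}
\WW(z,n(\sigma)g)=\psi'(\sigma z^3/6)\,\WW(z,g).
\end{equation}
If $g$ has bottom row $(y,x)$, then right translation of $W$ by $\exp(c_3e_3+c_4e_4+c_5e_5)$ multiplies $\WW(z,g)$ by $\psi'(c_3z+c_4x+c_5y)$. So $(y,x,z)$ are coordinates on the dual group of $C(F')$, and convolution along $C(F')$ allows us to multiply $\WW$ by any test function of $(y,x,z)$.
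\vskip 5pt

We use two charts, defined for $y$ and $x$ invertible respectively:
\[ \Phi(y,x,z)=\WW(z,w(y)n(x/y)),\qquad \Psi(y,x,z)=\WW(z,h(x)^{-1}\bar n(y/x)). \]
Note that $\Psi$ is smooth across $y=0$. The Steinberg relations give
\[ h(x)^{-1}\bar n(y/x)=(x,y)^{\pm1}\,n(1/xy)\,w(y)\,n(x/y), \]
with a universal sign. Replacing the symbol by its inverse if necessary, we get
\begin{equation}\label{E:chart}
\Phi(y,x,z)=(x,y)\,\psi'(-z^3/6xy)\,\Psi(y,x,z).
\end{equation}

For $v\notin S_0$ and $W=W^0$, invariance under $G(\OO')$ has the following consequences.
\begin{itemize}
\item[(U1)] $\WW$ vanishes unless $y,x,z\in\OO'$.
\item[(U2)] For integral arguments, $\Phi=1$ if $y$ is a unit, and $\Psi=1$ if $x$ is a unit. Moreover $\Phi$ depends only on $x$ and $z$ modulo $y$.
\item[(U3)] $\WW$ vanishes if some prime of $\OO'$ divides $x$ and $y$ but not $z$. This follows from \eqref{E:left} and the Iwasawa decomposition.
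\end{itemize}

\subsection{\bf Monic forms}
We call $\lambda$ {\em monic} if $\lambda=(\lambda_0,\lambda_2,0,1)$ with $\lambda_2\ne0$. In this case we put $r=-2\lambda_2/3$, so that
\[ \Delta=r^3-\lambda_0^2/3. \]
For $t$ in the ground field, write
\[ x=\tfrac12+\delta t,\qquad \nu=x\bar x=\tfrac14+3t^2,\qquad \Xi(t,s)=\frac{s^3}{2\nu}+\lambda_2s-\lambda_0t. \]

\begin{lemma}\label{L:crit}
Let $\lambda$ be monic over a field $F$ of characteristic prime to $6$. The following sets are in natural bijection:
\begin{itemize}
\item[(a)] the minimal $\lambda'\in\Lambda(F')$ with $\Tr\,\lambda'=\lambda$;
\item[(b)] the critical points of $\Xi$ in $\{(t,s)\in F^2:\nu\ne0\}$;
\item[(c)] the nonzero square roots $\varrho$ of $\Delta$ in $F$.
\end{itemize}
For corresponding elements, $\lambda_4'=x$ is invertible, $\lambda_3'=\delta s$, $2\varrho x=\varrho+\delta\lambda_0/3$ and $\Xi(t,s)=\varrho/2$. The Hessian of $\Xi$ at $(t,s)$ is a hyperbolic plane.
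\end{lemma}

\begin{proof}
Let $\lambda'$ be as in (a). If $\lambda_4'$ is not invertible, then $F'=F\times F$ and one component of $\lambda'$ is $(*,0,0,0)$. The other is then $(*,\lambda_2,0,1)$, which is not minimal. Hence $\lambda'=(z^3/6x^2,z^2/2x,z,x)$, with $x=\frac12+\delta t$ invertible and $z=\delta s$. The two remaining trace conditions are
\[ r=s^2/\nu,\qquad \lambda_0=-3ts^3/\nu^2, \]
and these are the equations of the critical points. Given a solution, $\varrho=-s^3/2\nu^2$ is a nonzero square root of $\Delta$. The inverse map is $t=\lambda_0/6\varrho$, $s=-2\nu\varrho/r$. The stated formulas follow by substitution. The Hessian has determinant $-(3s^2/2\nu^2)^2$.
\end{proof}

For a suitable ordering of the roots $t_i$ of a monic $f_\lambda$, one has
\[ (t_1+\omega t_2+\omega^2t_3)^3=(-3\delta)^3(\varrho+\delta\lambda_0/3). \]
Suppose that $F$ is local and $\varrho\in F$. Let $\chi_\varrho$ be the restriction of $\chi$ to the factor of $K_v=F\times F$ on which $\sqrt\Delta=\varrho$. By Kummer theory, $\chi_\varrho(a)=(\varrho+\delta\lambda_0/3,a)^{\pm1}$ for $a\in F^\times$, with a sign independent of $v$ and $\lambda$. We choose $\mathbb Z/3\cong\mu_3(\C)$ so that, at the critical point attached to $\varrho$,
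\begin{equation}\label{E:kummer}
(x,a)=\chi_\varrho(a)^{-1}.
\end{equation}

\subsection{\bf Unfolding on $G_2$}
For $a\in F^\times$ and $\lambda\in\Lambda(F)$, put $y=\delta a$. Let $X$ be the element of $\delta\langle e_0,e_2,e_3,e_4\rangle_F$ such that $[X,Y]=\frac{\lambda(Y)}{2y}e_5$ for all $Y\in\mathrm{Lie}(N)$. Define
\begin{align}\label{E:orbital}
I(a,\lambda;W)&=|a|\int_{C(F)\backslash N(F)}W(w(y)\,n\exp X)\,dn\\
&=|a|\iint_{F^2}\Phi\bigl(y,\tfrac{\lambda_4}2+yb,\tfrac{\lambda_3}2-yc\bigr)\,\psi(-\lambda_0b-\lambda_2c)\,db\,dc.\notag
\end{align}
For the second line, take $n=\exp(be_0+ce_2)$, move $\exp X$ to the left, and use $\psi'(yF)=1$. The same definition applies over $k_S$ and over $\A$. If $\lambda$ is monic, \eqref{E:chart} gives
\begin{equation}\label{E:monic}
I(a,\lambda;W)=|a|^{-1}\iint (x,y)\,\Psi(y,x,\delta s)\,\psi(\Xi(t,s)/a)\,dt\,ds.
\end{equation}

\begin{lemma}\label{L:unfold}
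If $\lambda\in\Lambda(k)$ has non-square discriminant, then $a_\lambda(\theta)=\sum_{a\in k^\times}I(a,\lambda;W_\theta)$.
\end{lemma}

\begin{proof}
Expand $\theta=\sum_{y\in k'}\theta_y$ along $Z(\A')$. Only the terms $y=\delta a$ with $a\in k$ contribute. By ($\Theta2$), the term $y=0$ is a sum over the minimal $\lambda'$ of trace $\lambda$. There are none, by Lemma \ref{L:crit} applied to a monic translate of $\lambda$.

By ($\Theta2$) again, $W_\theta$ is also the Fourier coefficient of $\theta$ along $C(\A')$ for $e_4^*$. Hence for $a\neq0$,
\begin{equation}\label{E:thetay}
\theta_y(g)=\sum_{\gamma\in C(k')\backslash N(k')}W_\theta(w(y)\gamma g).
\end{equation}
Since $\exp X$ is rational, $\theta_y(n)\psi_\lambda(n)^{-1}=\theta_y(n\exp X)$ for $n\in N(\A)$. Integration over $[C]$ leaves the terms $\gamma\in C(k)\backslash N(k)$, and the integral unfolds. The expansions along $C(\A')$ converge absolutely and uniformly on compact sets, which justifies these steps.
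\end{proof}

\begin{lemma}\label{L:equiv}
Let $M^1$ be the derived group of $M$. For $y\in F'^\times$, the map $W\mapsto(n\mapsto W(w(y)n))$ to the Schr\"odinger representation of $N(F')$ intertwines $M^1(F')$ with the Weil representation. For $m\in M(F)$,
\[ I(a,\lambda;mW)=|\det m|^2\,I(a\det m,\lambda^m;W). \]
\end{lemma}

\begin{proof}
The cover splits over $M^1(\A')$, as $\alpha$ is short. By \eqref{E:thetay}, $\theta_1|_{N(\A')}$ is the theta series of the Schwartz vector $R\theta:n\mapsto W_\theta(w(1)n)$. The map $R$ is equivariant for $g\in M^1(k')$, because both $\theta_1(ng)$ and the theta series of $gR\theta$ equal $\theta_1(g^{-1}ng)$. It is also equivariant for $g\in\exp(\A'e_1)$, because $W_\theta$ is left invariant under $w(1)gw(1)^{-1}\in\exp(\A'e_2)$. These elements generate a group containing $M^1(F')$. Conjugating by $h(y)$ gives the first claim.

For $y=\delta a$, the image of $N(F)$ in $(N/Z)(F')$ is Lagrangian. So integration over $C(F)\backslash N(F)$ spans the space of $N(F)$-invariant functionals on the Schr\"odinger representation. The perfect group $M^1(F)$ therefore fixes it, and this proves the formula for $m\in M^1(F)$. For $m=h(u)$ with $u\in F^\times$, we have $\det m=u$ and $w(y)m=w(yu)$, and the change of variables in $n$ contributes $|u|^3$. These two cases generate $M(F)$.
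\end{proof}

\subsection{\bf Unfolding on $\PGL_2$}
Put $d(a)=\diag(1,2a)$. For a Schwartz function $\xi$ on $H(F)$, define
\[ O(a,\lambda;\xi)=\int_F\int_{T(F)}\xi(n(\sigma)d(a)t)\,\psi(-\sigma)\chi(t)\,dt\,d\sigma. \]
For a Schwartz function $\xi$ on $H(\A)$, the Poincar\'e series
\[ \PP_\xi(g)=\sum_{\gamma\in n(k)\backslash H(k)}\int_\A\xi(n(\sigma)\gamma g)\psi(-\sigma)\,d\sigma \]
is rapidly decreasing with all its derivatives. If $K$ is a field, every element of $H(k)$ is uniquely of the form $n(\sigma)d(a)t$. Hence
\begin{equation}\label{E:unfoldH}
P_\lambda(\PP_\xi)=\sum_{a\in k^\times}O(a,\lambda;\xi).
\end{equation}

\begin{definition}
We say that $W$ and $\xi$ match at $\lambda$ if $I(a,\lambda;W)=O(a,\lambda;\xi)$ for all $a$.
\end{definition}

Let $u=\det m$ and $d_m=\diag(u,1)$. Conjugation by $d_m$ carries the torus of $\lambda$ to that of $\lambda^m$, compatibly with \eqref{E:transport}. So Lemma \ref{L:equiv} shows that
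\begin{equation}\label{E:move}
\text{$mW$ and $\xi$ match at $\lambda$}\iff\text{$W$ and $|u|^{-2}\xi(\,\cdot\,d_m)$ match at $\lambda^m$.}
\end{equation}
\vskip 10pt

\section{\bf The Local Comparison}

\subsection{\bf Forms with a rational root}\label{S:root}
Suppose that $\Delta\ne0$ and that $f_\lambda$ has a root in $\mathbb P^1(F)$. By \eqref{E:move}, we may take $\lambda=(\lambda_0,0,1,0)$, where $\lambda_0=-9\Delta/2$. For $s\in F$ and $g\in\SL_2(F)$, put
\[ \VV(s,g)=\WW(\tfrac12+\delta s,\,h(\delta)^{-1}g). \]
Then \eqref{E:left} and \eqref{E:orbital} become
\begin{gather}
\VV(s,n(\sigma)g)=\psi\bigl(\sigma(s^2/2-1/72)\bigr)\VV(s,g),\label{E:V1}\\
I(a,\lambda;W)=\iint\VV(s,w(a)n(b))\,\psi(-\lambda_0b)\,ds\,db.\label{E:V2}
\end{gather}

Let $\mathfrak h=\mathfrak{sl}_2(F)$, with quadratic form $\frac92\det$. Let $\omega_3$ and $\omega_1$ be the Weil representations of $\Mp_2(F)$ attached to $\mathfrak h$ and to the form $s^2/2$ on $F$. The sum of these two quadratic spaces is split, so $\omega_4=\omega_3\otimes\omega_1$ is a representation of $\SL_2(F)$ with trivial Weil index. For $\phi\in\Sch(\mathfrak h\oplus F)$, the function
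\[ \VV_\phi(s,g)=\int_F(\omega_4(g)\phi)\left(\mat{-1/18}c0{1/18},s\right)\psi(-9c)\,dc \]
satisfies \eqref{E:V1}.
\vskip 5pt

Let us compute \eqref{E:V2} for $\VV_\phi$. The operator $\omega_4(w(a))$ has kernel $|a|^{-2}\psi(-\langle\,\cdot\,,\cdot\,\rangle/a)$. Write its variable of integration as $\left(\mat{b'}{c'}{p'}{-b'},s'\right)$. By Fourier inversion, the integrals over $s$, $c$ and $b$ impose $s'=0$, $p'=2a$ and $b'^2+p'c'=\Delta$. Up to constants they contribute $|a|$, $|a|$ and $|a|^{-1}$. The remaining phase is $\psi(-b'/2a)$. Setting $b'=2a\sigma$, we find that \eqref{E:V2} is a nonzero constant multiple of
\begin{equation}\label{E:salie}
\int_F\phi\left(\Ad(n(\sigma)d(a))\mat0\Delta10,\,0\right)\psi(-\sigma)\,d\sigma.
\end{equation}
Here $\chi=1$, and the orbit $H(F)/T(F)$ of $\mat0\Delta10$ is closed in $\mathfrak h$. The restriction of $\phi(\cdot,0)$ to it is the integral along $T(F)$ of a Schwartz function $\xi$, and then \eqref{E:salie} equals $O(a,\lambda;\xi)$.

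\subsection{\bf Hecke operators}
For $\hk$ in the spherical Hecke algebra of $G(F)$, let $\hk^H$ be the spherical function on $H(F)$ with Satake transform $\mu\mapsto\hat\hk(c(\mu))$.

\begin{prop}\label{P:hecke}
Let $v\notin S_0$, and let $\lambda$ be integral with $\Delta$ a non-square unit. Then $\hk W^0$ and $\hk^H$ match at $\lambda$.
\end{prop}

\begin{proof}
The reduction of $f_\lambda$ has a simple rational root, so $M(\OO)$ moves $\lambda$ to the form of \S\ref{S:root}. Let $U=\exp\langle e_1,\dots,e_5\rangle$. For a smooth $G(F)$-module $\pi$, let $J(\pi)=\pi_{C(F),\psi_\lambda}$. This is an exact functor to modules over $\SL_2(F)\ltimes U(F)$.
\vskip 5pt

We first compute $J(\Theta_v)$. View $\Theta_v$ as a sheaf on the dual group of $C(F')$. Then $J(\Theta_v)$ consists of its compactly supported sections over the closed set $\Tr(y,x,z)=(0,0,1)$. On this set the stalks vanish where $x=y=0$, by ($\Theta2$). Elsewhere they are one-dimensional, by ($\Theta2$) and ($\Theta3$). So $W\mapsto\VV$ identifies $J(\Theta_v)$ with the space of smooth functions satisfying \eqref{E:V1} and compactly supported modulo $n(F)$. The elements $\exp(te_1)$, $\exp(te_2)$, $\exp(te_3)$ act on $\VV(\cdot,1)$ by $s\mapsto s-t$, by $\psi(ts)$ and by $\psi(t)$. Therefore
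\[ J(\Theta_v)\cong\Omega\otimes\omega_1,\qquad\Omega=\ind_{n(F)}^{\Mp_2(F)}\psi(-\,\cdot\,/72), \]
where $\omega_1$ is now the Heisenberg--Weil representation. By (U1)--(U3), $W^0$ corresponds to $\VV_{\phi^0\otimes1_\OO}$ with $\phi^0=1_{\mathfrak h(\OO)}$. This is $E^0\otimes1_\OO$, where $E^0\in\Omega$ is the spherical vector supported above $n(F)\SL_2(\OO)$.
\vskip 5pt

On spherical vectors, $\hk$ acts as an element of the Bernstein center of $G(F)$. That element acts on $J(\Theta_v)$ as $\zeta\otimes1$, with $\zeta$ an $\Mp_2(F)$-endomorphism of $\Omega$. By triangularity of supports, $E^0$ generates the spherical vectors of $\Omega$ under the spherical Hecke algebra of $\Mp_2(F)$. As this algebra is commutative, $\zeta$ acts on all spherical vectors as one Hecke operator $\tilde\hk$.
\vskip 5pt

Next we identify $\tilde\hk$. The integral $\int I(a,0;W)|a|^s\,d^\times a$ converges for $\mathrm{Re}(s)\gg0$, since $W$ has moderate growth and $\Phi$ has bounded support. It is not identically zero. By Lemma \ref{L:equiv} it gives a nonzero map $\Theta_v\to I_P(\mu)$ with $\mu=|\cdot|^{1/2-s}$. For $s$ in general position $I_P(\mu)$ is irreducible, so $J(I_P(\mu))$ is a quotient of $J(\Theta_v)$.

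Let $\bar B$ be the lower triangular subgroup of $\SL_2$. The open orbit of $\SL_2\ltimes U$ on $P\backslash G$ gives a submodule of $I_P(\mu)$. It is obtained by unnormalized compact induction from the character $h(u)\mapsto\mu(u)^{-1}|u|^{-3/2}$ of $\bar B\exp\langle e_1\rangle$. Applying $J$ and inducing in stages, we get $\tilde I(\mu^{-1})\otimes\omega_1$. Indeed, a factor $|u|^{-1/2}$ is absorbed by $\omega_1$, and $|u|^{-1}$ normalizes the induction from $\bar B$. Here $\tilde I$ is the principal series of $\Mp_2(F)$ formed with the inverse of the Weil index of $\omega_1$, that is, with the Weil index of $\omega_3$. So $\tilde\hk$ acts on the spherical vector of $\tilde I(\mu^{-1})$ by $\hat\hk(c(\mu))$, for infinitely many $\mu$ and hence for all $\mu$.
\vskip 5pt

By the unramified theta correspondence (\cite{Ra}, \cite[Ch.~5]{MVW}), spherical Hecke operators of $\Mp_2(F)$ and $H(F)$ with the same Satake transform act in the same way on $\phi^0$. Hence $\hk W^0$ corresponds to $\VV_\phi$ with $\phi=\hk^H\phi^0\otimes1_\OO$. Now $T(F)\subset H(\OO)$, and the integral points in the orbit of $\mat0\Delta10$ form a single $H(\OO)$-orbit. So \eqref{E:salie} equals $O(a,\lambda;\hk^H)$. The constant is $1$, as one sees by taking $\hk=1$ and $a=1$.
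\end{proof}

\subsection{\bf The fundamental lemma}
We need the identity of Duke and Iwaniec \cite{DI}, in a form which covers both classes of $q$ modulo $3$.

\begin{lemma}\label{L:DI}
Let $q$ be prime to $6$, let $\kappa$ be a character of order $3$ of $\F_q'^\times/\F_q^\times$, and let $e$ be a nontrivial character of $\F_q$. For $A\in\F_q^\times$,
\[ \sum_{s\in\F_q}e(s^3-3As)=\sum_{u\bar u=A^3}\kappa(u)\,e(\Tr\,u). \]
\end{lemma}

\begin{proof}
It suffices to show that $s^3-3As-B$ has $1+\sum\kappa(u)$ distinct roots in $\F_q$, where $u$ runs over the elements of norm $A^3$ and trace $B$. The discriminant is $-27(B^2-4A^3)$. If it is a non-square, there is one root and no $u$. If it is zero, there are two roots, and the only $u$ lies in $\F_q$. If it is a nonzero square, there are two conjugate elements $u$. By Cardano's formula there are then three roots if $\kappa(u)=1$, and none otherwise.
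\end{proof}

\begin{prop}\label{P:FL}
Let $v\notin S_0$, and let $\lambda$ be good at $v$. Then $W^0$ and $1_{H(\OO)}$ match at $\lambda$.
\end{prop}

\begin{proof}
Both sides vanish for $\val(a)<0$ and equal $1$ for $\val(a)=0$. So let $\val(a)>0$.

Represent $t\in T(F)$ by $p+p'\sqrt\Delta$ with $(p,p')$ primitive. Then $n(\sigma)d(a)t\in H(\OO)$ if and only if $\val(p^2-\Delta p'^2)=\val(a)$ and $\sigma\equiv-p/2ap'$ modulo $\OO$. It follows that
\begin{equation}\label{E:unitH}
O(a,\lambda;1_{H(\OO)})=\begin{cases}
\sum_{\varrho\in F,\ \varrho^2=\Delta}\chi_\varrho(a)^{-1}\psi(\varrho/2a)&\text{if }\val(\Delta)=0,\\
1&\text{if }\val(\Delta)=\val(a)=1,\\
0&\text{otherwise.}\end{cases}
\end{equation}
The reduction of $\lambda$ is not minimal, so $f_\lambda$ and its Hessian are both nonzero at some point of $\mathbb P^1(\F_q)$. Using $M(\OO)$, we may thus assume that $\lambda$ is monic with $r$ a unit. There are two cases.
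\vskip 5pt

\noindent\underline{Case (i)}: $\val(a)\ge2$. On the part of \eqref{E:monic} where $x$ is a unit, the amplitude is $(x,a)$, which depends only on $t$ modulo $\varpi$. Apply stationary phase, using Lemma \ref{L:crit} over $\F_q$ and over $F$. A critical point contributes $(x,a)\psi(\varrho/2a)$, with no Gauss sum since the Hessian is hyperbolic. By \eqref{E:kummer}, the total is \eqref{E:unitH}.

It remains to see that the rest of the integral vanishes. This part occurs only when $F'=F\times F$. Since $\val(y)\ge2$, the elements $\exp(\varpi^{-1}\OO'e_i)$ for $i=0,2,3,4$ commute in the Schr\"odinger representation. So $\Phi(y,\cdot,\cdot)$ is a sum of eigenvectors, indexed by elements $\lambda'\in\Lambda(\F_q')$. By Lemma \ref{L:equiv}, the set of $\lambda'$ which occur is stable under $M^1(\F_q')$. Those with $\lambda_4'=x$ invertible are equal to $(z^3/6x^2,z^2/2x,z,x)$, by \eqref{E:chart} and (U2). The same holds on each field factor separately, where every nonzero orbit meets $\lambda_4'\ne0$. So all $\lambda'$ which occur are minimal. An eigenvector contributes to $I$ only if $\Tr\,\lambda'\equiv\lambda$, and then $x$ is a unit by Lemma \ref{L:crit}.
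\vskip 5pt

\noindent\underline{Case (ii)}: $\val(a)=1$. Put $\kappa(x)=(x,a)$ and $e(t)=\psi(t/a)$, viewed on $\F_q'^\times$ and $\F_q$. By (U1) and (U2), $qI(a,\lambda;W^0)$ is a sum over $(t,s)\in\F_q^2$. The terms with $\nu\ne0$ give
\[ \sum_{t:\,\nu\ne0}\kappa(x)e(-\lambda_0t)\sum_se\Bigl(\frac{s^3-3\nu rs}{2\nu}\Bigr). \]
Apply Lemma \ref{L:DI} and substitute $u=\nu\bar x\,\eta$, with $\eta=\eta_0+\delta\eta_1$. The factor $\kappa(x)$ cancels, and we obtain
\[ \sum_{\eta\bar\eta=r^3}\kappa(\eta)\,e(\eta_0/2)\sum_{t:\,\nu\ne0}e\bigl(t(3\eta_1-\lambda_0)\bigr). \]
If $t$ ran over all of $\F_q$, this would be
\[ q\sum_{\eta_0^2=\Delta}\kappa(\eta_0+\delta\lambda_0/3)\,e(\eta_0/2), \]
which is $q$ times \eqref{E:unitH}. If $F'$ is a field, $\nu$ never vanishes and we are done.

If $F'=F\times F$, then $\nu$ vanishes at two points $t=\pm t_0$. By (U3), the true terms at these points are constant multiples of $e(\mp\lambda_0t_0)$. The terms we added are Gauss sums times $e(\mp\lambda_0t_0)$. None of these constants depends on $\lambda$. Hence
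\[ I(a,\lambda;W^0)-O(a,\lambda;1_{H(\OO)})=c_+e(-\lambda_0t_0)+c_-e(\lambda_0t_0), \]
with $c_\pm$ independent of $\lambda$. By Proposition \ref{P:hecke}, the left side vanishes when $\Delta$ is a non-square unit. Since $q>16$, Hasse's bound provides, for each $\lambda_0\in\F_q^\times$, an $r\in\F_q^\times$ with $r^3-\lambda_0^2/3$ a non-square. So the right side vanishes on $\F_q^\times$, and $c_\pm=0$.
\end{proof}

\subsection{\bf Smooth transfer}

\begin{prop}\label{P:transfer}
Let $v$ be any place and $\Delta(\lambda)\ne0$. Then every $W$ matches some Schwartz function $\xi$ at $\lambda$.
\end{prop}

\begin{proof}
\underline{Case (i)}: $v$ is archimedean. Then we are in the setting of \S\ref{S:root}, and it suffices to show that $\VV=\VV_\phi$ for some $\phi$.

Write $g=h(u)g_0$, with $u>0$ and $g_0$ in the standard maximal compact subgroup. We claim that $\VV(s,g)$ and its derivatives decrease rapidly in $|s|+u+u^{-1}$. The function $W$ has uniform moderate growth. Differentiation along $C(F')$ gives the decay in $|s|+u^{-1}$. On some field factor we have $|\frac12+\delta s|\ge\frac12$. Differentiation along $\Ad(g_0^{-1})e_0$ on that factor gives the decay in $u$, by \eqref{E:left}.

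After a partial Fourier transform in $c$, the space of $\omega_4$ becomes $\Sch(F^2,\Sch(F^2))$. Here $\SL_2(F)$ acts linearly on the outer variable, and by a Weil representation $\omega_2$ on the inner variables $(b,s)$. In suitable coordinates,
\[ \VV_\phi(s,g)=\bigl(\omega_2(g)\,\phi((0,1)g)\bigr)(-1/18,s). \]
Choose a Schwartz function $\phi_1$ with $\phi_1(-1/18)=1$, and put $\phi((0,1)g)=\omega_2(g)^{-1}(\phi_1\otimes\VV(\cdot,g))$ for $g=h(u)g_0$. By the claim, $\phi$ is a Schwartz function, flat at the origin. It satisfies $\VV_\phi=\VV$.
\vskip 5pt

\noindent\underline{Case (ii)}: $v$ is finite. Take $\lambda$ monic. The function $I(a,\lambda;W)$ is locally constant and vanishes for large $|a|$. We claim that for small $|a|$,
\begin{equation}\label{E:germ}
I(a,\lambda;W)=\sum_{\varrho\in F,\ \varrho^2=\Delta}c_\varrho\,\chi_\varrho(a)^{-1}\psi(\varrho/2a).
\end{equation}
By convolution along $C(F')$, write $W=W'+\sum_\varrho W_\varrho$. Here $W_\varrho$ is obtained by cutting off to a small neighbourhood of the point $(y,x,z)=(0,x,\delta s)$ attached to $\varrho$ in Lemma \ref{L:crit}. For $W_\varrho$, the amplitude in \eqref{E:monic} is a constant times $\chi_\varrho(a)^{-1}$, by \eqref{E:kummer}. Stationary phase then gives the term $\varrho$ of \eqref{E:germ}.

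By ($\Theta2$) and Lemma \ref{L:crit}, the vector defining $W'$ has image zero in the coinvariants of $\Theta_v$ under $(Z(F')N(F),\psi_\lambda)$. The functional $I(a,\lambda;\cdot)$ is $(N(F),\psi_\lambda)$-equivariant, and any given element of $Z(F')$ fixes it once $|a|$ is small. So $I(a,\lambda;W')=0$ for small $|a|$, proving the claim.
\vskip 5pt

The map $(\sigma,a,t)\mapsto n(\sigma)d(a)t$ is an open embedding, so every function in $C_c^\infty(F^\times)$ has the form $O(a,\lambda;\xi)$. It remains to produce the germs in \eqref{E:germ}. For $t=p+\sqrt\Delta$ and $u=(p^2-\Delta)/2a$, we have in $H(F)$
\[ d(a)t=n(p/2a)\mat0{-u}1p. \]
Moreover,
\[ \psi(p/2a)=\psi(\varrho/2a)\,\psi\bigl(u/(p+\varrho)\bigr),\qquad\chi(t)=\chi_\varrho\bigl((p+\varrho)^2/2au\bigr), \]
and near $p=\varrho$ the measure $dt$ is a constant multiple of $du/|u|$. So the characteristic function of a small neighbourhood of $\mat0{-1}1\varrho$ yields a nonzero multiple of the germ attached to $\varrho$.
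\end{proof}
\vskip 10pt

\section{\bf Proof of the Main Theorem}

\subsection{\bf The period identity}
From now on $\tau$ is non-dihedral, and $S\supset S_0$ contains the places where $\tau$ ramifies.

\begin{thm}\label{T:identity}
Let $\lambda\in\Lambda(k)$ have non-square discriminant and be good outside $S$. Let $\theta\in\Theta_S$ and $\xi=\xi_S\otimes\bigotimes_{v\notin S}1_{H(\OO_v)}$, and suppose that $W_S$ and $\xi_S$ match at $\lambda$. Let $u_\xi$ be the orthogonal projection of $\PP_\xi$ to $\tau$. Then
\[ a_\lambda(\pr_\tau\theta)=P_\lambda(u_\xi). \]
\end{thm}

\begin{proof}
Let $\Sigma$ be the set of places outside $S$ which are inert in $K$. By Lemma \ref{L:unfold}, equation \eqref{E:unfoldH}, and Propositions \ref{P:hecke} and \ref{P:FL},
\[ a_\lambda(\hk\theta)=P_\lambda(\hk^H\PP_\xi) \]
for every $\hk$ in the tensor product of the spherical Hecke algebras at the places of $\Sigma$.

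This algebra is generated by the fundamental characters of $G_2(\C)$ at these places. On both sides they act by bounded self-adjoint operators which commute with derivatives. The functionals $a_\lambda$ and $P_\lambda$ are continuous for a suitable $L^2$-Sobolev norm. By the spectral theorem, each side is therefore the integral of $\hat\hk$ against a finite complex measure, supported on a compact subset of $\prod_{v\in\Sigma}\mathbb R^2$. By the Stone--Weierstrass theorem, the two measures are equal.

We evaluate them on the countable set $\mathcal C$ of parameters which equal $c(\tau_v)$ for almost all $v\in\Sigma$. The continuous spectra do not contribute. Indeed, in a family of Eisenstein series, the Satake parameter at a given place takes a given value only on a null set.
\vskip 5pt

Let $\pi$ be a discrete automorphic representation of $G$ with parameter in $\mathcal C$. By \cite[Corollary 3.10]{GST}, every discrete automorphic representation of $G$ has a weak lift to $\GL_8$ with respect to $1\oplus\mathrm{std}$. Let $\Pi$ be the isobaric lift of $\pi$, and put
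\[ \Pi_\tau=\tau|\cdot|^{1/2}\boxplus\tau|\cdot|^{-1/2}\boxplus\Sym^2\tau\boxplus1. \]
The four summands are cuspidal by \cite{GJ}. Let $\epsilon$ be the quadratic character of $K/k$. Then
\[ \Pi\boxplus(\Pi_\tau\otimes\epsilon)\quad\text{and}\quad\Pi_\tau\boxplus(\Pi\otimes\epsilon) \]
agree at almost all places, whether inert or split in $K$. By \cite{JS} they have the same cuspidal summands. No summand of $\Pi_\tau$ occurs in $\Pi_\tau\otimes\epsilon$: for the first two because $\tau$ is non-dihedral, and for the last two by central characters. Hence $\Pi=\Pi_\tau$, and $\pi$ has parameter $c(\tau_v)$ almost everywhere. So the measure of $\mathcal C$ on the left is $a_\lambda(\pr_\tau\theta)$.

On the right, $\PP_\xi$ is orthogonal to the one-dimensional representations. If a cuspidal $\tau'$ gives a parameter in $\mathcal C$, the same argument shows that $\Pi_{\tau'}=\Pi_\tau$, so that $\tau'=\tau$. Thus the measure of $\mathcal C$ on the right is $P_\lambda(u_\xi)$.
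\end{proof}

We shall combine this with the following results of Waldspurger \cite{W2}.
\begin{itemize}
\item The spaces $\Hom_{T(k_v)}(\tau_v\otimes\chi_v,\C)$ have dimension at most $1$.
\item $P_\lambda$ is nonzero on $\tau$ if and only if these spaces are all nonzero and $L(1/2,\tau\times\rho_\lambda)\ne0$.
\item If $\lambda$ is good outside $S$ and $u\in\tau$ is spherical outside $S$, then with our measures
\begin{equation}\label{E:wald}
|P_\lambda(u)|^2=c_S\cdot|\Delta|_S^{1/2}\cdot L(1/2,\tau\times\rho_\lambda)\int_{T(k_S)}\langle tu,u\rangle\chi(t)\,dt.
\end{equation}
Here $c_S\ne0$ depends only on $\tau$, $S$ and the algebra $E\otimes k_S$.
\end{itemize}

We also note a density statement. The images of the pure tensors of $\Theta_S$ span a dense $G(k_S)$-stable space of smooth vectors in $V_S(\tau)$. This space is therefore dense in the space of all smooth vectors. So are the automorphic forms in $V_S(\tau)$, since $V_S(\tau)$ decomposes discretely. Hence a linear relation among Fourier coefficients holds on one of these three spaces if and only if it holds on the others.

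\subsection{\bf Proof of Theorem \ref{T:main}(i)}
If $P_\lambda$ vanishes on $\tau$, then $a_\lambda$ vanishes on $V(\tau)$, by Proposition \ref{P:transfer} and Theorem \ref{T:identity}.
\vskip 5pt

Conversely, suppose that $P_\lambda\ne0$ on $\tau$. Choose $S$ so large that $\lambda$ is good outside $S$ and $P_\lambda$ is nonzero on the vectors spherical outside $S$. On these vectors it is a product of local functionals $\ell_v$, for $v\in S$.

We claim that $\ell_v$ is nonzero on the subspace $C_c^\infty(F^\times)$ of the Kirillov model. Otherwise the Fourier transform of $\sigma\mapsto\ell_v(n(\sigma)u)$ is supported at $0$ for every $u$. Then $\ell_v$ is invariant under $n(F)$ if $v$ is finite, and is killed by a power of its Lie algebra if $v$ is archimedean. The same holds for the $T(F)$-conjugates of $n(F)$. So $\ell_v$ generates a finite-dimensional representation, which is impossible as $\tau_v$ is infinite-dimensional.

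Now take $\xi_S(bt)=\xi_1(b)\xi_2(t)$, with $\xi_1$ and $\xi_2$ test functions on the upper triangular subgroup and on $T(k_S)$. The inner product of $\tau_v$ is the $L^2$-product in the Kirillov model. So unfolding $\langle\PP_\xi,u\rangle$ gives
\[ u_\xi=\int\xi_2(t)\,t^{-1}u_1\,dt, \]
where $u_1$ is spherical outside $S$, and its Kirillov function at $S$ can be any element of $C_c^\infty(k_S^\times)$. By the claim, we can arrange that $P_\lambda(u_\xi)\ne0$.

The function $O(\cdot,\lambda;\xi_S)$ lies in $C_c^\infty(k_S^\times)$. By translation, convolution along $C(k_S')$ and a partition of unity, every test function supported where $y$ is invertible occurs as $\Phi$ for some $\theta\in\Theta_S$. So by \eqref{E:orbital}, some $\theta$ matches $\xi_S$. Theorem \ref{T:identity} gives $a_\lambda(\pr_\tau\theta)\ne0$, as desired.

\subsection{\bf Proof of Theorem \ref{T:main}(ii)}
Choose $S$ so that $\varphi\in V_S(\tau)$. Let $\theta\in\Theta_S$ be a pure tensor. By Proposition \ref{P:transfer}, there is a $\xi_S$ matching $m\theta$ at $\lambda$. By \eqref{E:move} and Theorem \ref{T:identity},
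\[ a_\lambda(m\,\pr_\tau\theta)=P_\lambda(u_\xi),\qquad |\det m|_S^2\,a_{\lambda'}(\pr_\tau\theta)=P_{\lambda'}(d_mu_\xi). \]
On the vectors spherical outside $S$, both $P_\lambda$ and $P_{\lambda'}\circ d_m$ lie in $\Hom_{T(k_S)}(\tau_S\otimes\chi_S,\C)$, by \eqref{E:transport}. If this space is zero, all the coefficients vanish and there is nothing to prove. Otherwise, write the two functionals as $c\ell$ and $c'\ell$, with $\ell$ a generator. Then
\[ c\,|\det m|_S^2\,a_{\lambda'}(\varphi)=c'\,a_\lambda(m\varphi), \]
first for $\varphi=\pr_\tau\theta$, and then in general by density. We have $|\Delta(\lambda')|_S=|\det m|_S^2|\Delta(\lambda)|_S$. So \eqref{E:wald} shows that, for some constant $c_0\ne0$,
\[ |c|^2=c_0\,L(1/2,\tau\times\rho_\lambda),\qquad|c'|^2=c_0\,|\det m|_S\,L(1/2,\tau\times\rho_{\lambda'}). \]
Taking squares of absolute values gives the formula, since $\delta_P(m)=|\det m|_S^3$. This completes the proof of Theorem \ref{T:main}.

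\subsection{\bf Proof of Corollary \ref{C:nonvan}}
Suppose that $L(1/2,\tau)\ne0$. By \cite[Theorem B]{FH}, there is a quadratic field $K$, split at the archimedean places and at the places where $\tau$ ramifies, whose character $\epsilon$ satisfies $L(1/2,\tau\otimes\epsilon)\ne0$. Theorem \ref{T:main}(i) for $E=k\times K$ then gives $V(\tau)\ne0$.
\vskip 5pt

Now let $\pi$ be an irreducible summand of $V(\tau)$. The representation $I_P(\mu)$ is irreducible for $|\mathrm{Re}\,\mu|<1/2$, by \cite[Theorem 3.1]{Mu}. Hence $\pi_v=I_P(\mu_v)$ for all $v$ outside a finite set $S$. Let $\Sigma$ be the given finite set of places, and let $\Lambda_v\subset\Lambda(k_v)$ be the open orbit attached to $E_v$. Add two places to $\Sigma$, prescribing a cubic field at one and a non-square discriminant at the other. Any $\lambda\in\Lambda(k)$ lying in all the $\Lambda_v$ then defines a non-Galois cubic field. By Theorem \ref{T:main}(i), it suffices to find one such $\lambda$ with $a_\lambda\ne0$ on $\pi$. Infinitely many fields are then obtained by enlarging $\Sigma$.
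\vskip 5pt

For $v\in\Sigma$, view $\pi_v$ as a sheaf on the dual group of $\exp\langle e_4,e_5\rangle$. Its sections away from the origin are compactly induced, from $n(F)$ to $\SL_2(F)$, from the stalk at $e_4^*$. This stalk is a smooth $N(F)$-module. Its submodule supported on $\Lambda_v$ is nonzero, because $I_P(\mu_v)$ contains $C_c^\infty(N(F))$. Inducing this submodule gives a nonzero $\SL_2(F)$-stable subspace $\pi_v^0\subset\pi_v$. Its image in $(\pi_v)_{N,\psi_\lambda}$ is zero if $\lambda_4=0$, and also if $\lambda_4=1$ and $\lambda\notin\Lambda_v$.

Take a nonzero $\varphi\in\pi$ with components in $\pi_v^0$ for $v\in\Sigma$. Its Fourier expansion is
\[ \varphi(g)=\sum_{\lambda_4=0}a_\lambda(g\varphi)+\sum_{\gamma\in n(k)\backslash\SL_2(k)}\ \sum_{\lambda_4=1}a_\lambda(\gamma g\varphi). \]
If no $\lambda$ of the desired kind existed, $\varphi$ would vanish on $G(\A^\Sigma)$. But $G(k)G(\A^\Sigma)$ is dense in $G(\A)$ by weak approximation. This contradiction completes the proof.
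\vskip 10pt

\end{document}
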